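# De Giorgi's conjecture for fully nonlinear isotropic equations up to dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a uniformly elliptic, rotationally invariant operator of class $C^{1,\alpha}$. We prove that monotone entire solutions of the phase transition equation $F(D^2u)=f(u)$ with pointwise limits $\pm1$ are one-dimensional for $n\le 8$. No assumption is made on the level sets, and the dimension is optimal for this class of equations. Although no energy is available, we show that in every dimension the blow-downs of the level sets are area-minimizing.

## 1. Introduction

We study viscosity solutions $u:\mathbb R^n\to[-1,1]$, $n\ge2$, of

$$F(D^2u)=f(u) \tag{1.1}$$

such that

$$u \text{ is nondecreasing in } x_n,\qquad \lim_{x_n\to\pm\infty}u(x',x_n)=\pm1\quad\text{for each }x'\in\mathbb R^{n-1}. \tag{1.2}$$

The limits are not assumed to be uniform. Our standing hypotheses are:

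**(H1)** $F\in C^{1,\alpha}_{\rm loc}$ for some $\alpha\in(0,1]$, $F(0)=0$, and $F(O^TXO)=F(X)$ for all orthogonal $O$. For some $0<\lambda\le\Lambda$,
$$\lambda\operatorname{tr}Y\le F(X+Y)-F(X)\le\Lambda\operatorname{tr}Y\qquad\text{whenever }Y\ge0.$$

**(H2)** $f\in C^1([-1,1])$, $f(\pm1)=0$ and $f'(\pm1)>0$. There is an increasing $g\in C^2(\mathbb R)$ with $g(\pm\infty)=\pm1$ such that $g(x_n)$ solves (1.1).

We assume neither convexity of $F$ nor closeness to the Laplacian. One example is $\Delta u+\sum_i\arctan\lambda_i(D^2u)=u^3-u$, where the $\lambda_i$ are the eigenvalues.

### Previous results

De Giorgi conjectured that bounded monotone solutions of $\Delta u=u^3-u$ are one-dimensional for $n\le8$. This was proved by Ghoussoub and Gui [GG] for $n=2$, by Ambrosio and Cabré [AC] for $n=3$, and by Savin [S1] for $n\le8$ under (1.2). Del Pino, Kowalczyk and Wei [DKW] constructed counterexamples satisfying (1.2) for $n\ge9$.

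Recent preprints remove the limit condition for $n=4$ [C+, L+]; see [Fa] for further results and announcements up to dimension eight. An anisotropic version in $\mathbb R^4$ is proved in [CLL]. All these results concern Euler–Lagrange equations.

For fully nonlinear equations, the best results we know of are the following.

- De Silva and Savin [DS] proved the conjecture for $n=2$, for every uniformly elliptic $F$ that has the same one-dimensional solution in all directions. Dolbeault and Monneau [DM] had treated isotropic equations in the plane, assuming that the level lines have bounded curvature.
- For $n\ge3$, Savin [S2] proved symmetry under (1.2) when the zero level set is *assumed* to be Lipschitz, flat, or bounded on one side by a hyperplane. See [BD] for the case of uniform limits.

To our knowledge, no result without such an a priori assumption was known in any dimension $n\ge3$. For the Laplacian, the large-scale shape of the level sets is controlled by $\Gamma$-convergence and density estimates, and both require an energy.

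### New results

Let $u$ satisfy (1.1) and (1.2), and assume (H1) and (H2).

**Theorem 1.** *If $n\le8$, then $u(x)=g(x\cdot\nu+t)$ for some unit vector $\nu$ and some $t\in\mathbb R$.*

The class contains the Allen–Cahn equation, so by [DKW] the theorem fails for $n\ge9$. It follows from two results that hold in every dimension.

**Theorem 2.** *Let $x_k\in\mathbb R^n$, $R_k\to\infty$ and $u_k(x)=u(x_k+R_kx)$. After passing to a subsequence, there is a partition $\mathbb R^n=E^-\cup S\cup E^+$ such that:*

1. *$E^\pm$ are open perimeter-minimizing sets with $\partial E^-=\partial E^+=S$, which may be empty;*
2. *$u_k\to\pm1$ locally uniformly in $E^\pm$;*
3. *for each $c\in(-1,1)$, the sets $\{u_k=c\}$ converge to $S$ locally in the Hausdorff sense.*

**Theorem 3.** *If $S$ is a hyperplane for $x_k=0$ and some sequence $R_k\to\infty$, then $u(x)=g(x\cdot\nu+t)$. In particular, this holds if $\{u=0\}\subset\{|x_n|\le K(1+|x'|)\}$ for some $K$.*

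Unlike the planar theorem of [DS], these results use the limit condition in (1.2) and the smoothness and isotropy of $F$. In particular, they do not cover Pucci's extremal operators.

### Method

We use solutions of geometric variational problems as barriers. Given any bounded family of large balls inside one phase, we show that the phase contains an almost outward-minimizing hull of the family (Section 3). Hence the blow-down of each phase is outward minimizing.

The main difficulty is inward minimality. A priori, a phase could be bordered by a region of fine oscillations, in which the opposite phase disappears under blow-down. We prove a contact-set estimate with asymptotically sharp constant (Section 4). It shows that almost all of the boundary of a phase is covered by microscopic balls of the opposite phase. The hull of these balls has to pay for both sides of this thin layer, and this yields inward minimality (Section 5). The hulls also give improvement of flatness, with no Harnack inequality for level sets (Section 6).

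Several ingredients come from earlier work. The perturbed profiles and the use of contact sets are from [S1, DS]. Testing with distance functions is in the spirit of [ESS], and minimizing hulls are familiar from [HI]. The penalization in Section 6 is a form of the selection principle [CL]. The last step is the sliding method, as in [BHM].

## 2. Preliminaries

Constants $c,C$ depend only on $n,F,f$ unless otherwise indicated. For a matrix, $|A|$ is the operator norm.

### 2.1. The phases

We use two standard facts about viscosity solutions with values in $[-1,1]$; see [CC, CIL].

**(P1)** Entire solutions are uniformly Hölder continuous, and their locally uniform limits are solutions.

**(P2)** Any two solutions satisfy $\mathcal M^+(D^2(U-\tilde U))\ge f(U)-f(\tilde U)$, where $\mathcal M^+$ is Pucci's maximal operator. Thus $f(U)\le f(\tilde U)$ at a maximum point of $U-\tilde U$. By the strong maximum principle, ordered solutions that touch coincide. In particular $|u|<1$.

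Fix $\gamma\in(0,1/4)$ such that $f'>0$ on $[-1,-1+2\gamma]\cup[1-2\gamma,1]$. Set
$$N=\{u<-1+\gamma\},\qquad P=\{u>1-\gamma\},\qquad Z=\mathbb R^n\setminus(N\cup P).$$
By (1.2), the open sets $N+te_n$ increase with $t$ and exhaust $\mathbb R^n$. Replacing $u(x),F(X),f(s)$ by $-u(-x),-F(-X),-f(-s)$ preserves the hypotheses and exchanges the phases. So every statement about $N$ has a counterpart for $P$.

In $N$ we have $\mathcal M^+(D^2u)\ge c(1+u)$. Comparison in a ball about $x$ with a multiple of $\sum_i\cosh(\mu(y_i-x_i))$, with $\mu$ small, gives
$$1+u(x)\le Ce^{-c\operatorname{dist}(x,N^c)}. \tag{2.1}$$

### 2.2. Sets of finite perimeter

We write $\operatorname{Per}$ for perimeter, $\partial^*$ for the reduced boundary, and $\omega$ for the volume of the unit ball of $\mathbb R^{n-1}$. We use the basic theory in [Gi, Ma], including
$$\operatorname{Per}(A\cap B)+\operatorname{Per}(A\cup B)\le\operatorname{Per}(A)+\operatorname{Per}(B). \tag{2.2}$$

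A set $E$ is a *$\kappa$-minimizer* in an open set $\Omega$ if
$$\operatorname{Per}(E;B)\le\operatorname{Per}(E';B)+\kappa|E\triangle E'|$$
whenever $B\Subset\Omega$ is a ball and $E\triangle E'\Subset B$. A *minimizer* is a $0$-minimizer. We represent $E$ by the open set of points near which it has full measure. Then $\partial E$ is the closure of $\partial^*E$, and $\mathcal H^{n-1}(\partial E\setminus\partial^*E)=0$. The following facts are classical [Ma, Part III].

**(G1)** If $x\in\partial E$, $B_r(x)\subset\Omega$ and $\kappa r\le1$, then $E$ and its complement each occupy volume at least $cr^n$ in $B_r(x)$. If $E$ is a minimizer in $\mathbb R^n$ and $x\in\overline E$, then $E\cap B_r(x)$ contains a ball of radius $cr$, for every $r>0$.

**(G2)** A boundary point at which $E$ lies locally on one side of a smooth hypersurface through that point is regular. Indeed, a nontrivial minimizing cone contained in a half-space is that half-space.

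**(G3)** Let $E$ be a $\kappa$-minimizer in $B_{3/4}$ which lies there between the half-spaces $\{y\cdot\nu<\pm\delta\}$, with $\delta+\kappa\le c$. For each $y_0\in\partial E\cap B_{1/4}$ there is a unit vector $\nu'$ such that, in $B_r(y_0)$ for every $r\le c$, the set $E$ lies between
$$\{(y-y_0)\cdot\nu'<\pm C(\delta+\sqrt\kappa)\,r^{5/4}\}.$$
This is the reverse Poincaré inequality combined with the $C^{1,1/4}$ regularity theorem [Ma, Chapters 24 and 26].

### 2.3. Profiles

Put $\varphi(a)=F(a\,\nu\otimes\nu)$. This does not depend on the unit vector $\nu$, and $\lambda\le\varphi'\le\Lambda$. By rotational invariance, $DF(a\,\nu\otimes\nu)$ acts on $\nu^\perp$ as a scalar $\varphi_1(a)\in[\lambda,\Lambda]$. Hence, for bounded $a$ and bounded symmetric $B$ with $B\nu=0$,
$$F(a\,\nu\otimes\nu+B)=\varphi(a)+\varphi_1(a)\operatorname{tr}B+O(|B|^{1+\alpha}). \tag{2.3}$$

Define $W\in C^2([-1,1])$ by $W'=\varphi^{-1}\circ f$ and $W(-1)=0$. Then $g''=W'(g)$ and $g'=\sqrt{2W(g)}$. Consequently $W>0$ on $(-1,1)$, $W(\pm1)=W'(\pm1)=0$, and $W''(\pm1)>0$.

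Given $\varepsilon\in(0,1]$, choose a compact interval $J\subset(-1,1)$ and a smooth function $\zeta$ such that
$$\zeta'=-1\ \text{ outside }J,\qquad \zeta'\le\tfrac\varepsilon2\sqrt{2W}\ \text{ on }J,\qquad \zeta(-1)<0<\zeta(1).$$
This is possible when $[-1,1]\setminus J$ is short enough.

Let $\eta>0$ be small, depending on $\varepsilon$. Then $W_\eta=W+\eta\zeta$ has exactly one zero $s_\eta$, and $1+s_\eta$ is comparable to $\sqrt\eta$. Moreover,
$$W_\eta(s)\ge c_\varepsilon(s-s_\eta)(s-s_\eta+\sqrt\eta)\ \text{ on }[s_\eta,0],\qquad W_\eta(s)\ge c_\varepsilon\big((1-s)^2+\eta\big)\ \text{ on }[0,1].$$

The *$(\varepsilon,\eta)$-profile* is the increasing bijection $G:[t_-,t_+]\to[s_\eta,1]$ defined by
$$G^{-1}(s)=\int_{\min J}^s(2W_\eta)^{-1/2}.$$
The bounds above give $|t_\pm|\le C_\varepsilon|\log\eta|$. We have $G''=W_\eta'(G)$ and $G'(t_-)=0$, so $G$ extends evenly across $t_-$ as a $C^2$ function. On $[t_-,t_+]$ we have $|G'|+|G''|\le C$ and
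$$G''-W'(G)\le\varepsilon\eta\,G',\qquad\text{with}\quad G''-W'(G)=-\eta\ \text{ where }G\notin J. \tag{2.4}$$
As $\eta\to0$, $G$ converges locally uniformly to the translate $g_J$ of $g$ with $g_J(0)=\min J$.

To each profile we associate
$$D=\{u\ge s_\eta\},\qquad \tau=G^{-1}\circ u:D\to[t_-,t_+).$$
By (2.1),
$$N^c\subset D,\qquad |\tau(x)|+\operatorname{dist}(x,N^c)\le C_\varepsilon|\log\eta|\quad\text{for }x\in D. \tag{2.5}$$

**Lemma 4 (testing).** *Let $x\in D$ and $|\nu|=1$, and let $A$ be symmetric with $A\nu=0$ and $|A|\le1$. Suppose that*
$$\tau(x+v)\le\tau(x)+\nu\cdot v+\tfrac12Av\cdot v+o(|v|^2)\qquad\text{for }x+v\in D.$$
*Then, with constants independent of $\varepsilon$ and $\eta$:*

*(a) $\operatorname{tr}A\ge-C(\varepsilon\eta+|A|^{1+\alpha})$;*

*(b) if $u(x)\notin J$, then $|A|\ge c\eta$.*

*Proof.* Compose the right-hand side with the evenly extended $G$. The result is at least $s_\eta$, so it touches $u$ from above at $x$ in a full neighborhood. Evaluating $G$ and its derivatives at $\tau(x)$, we get
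$$\varphi(W'(G))=f(u(x))\le F(G''\nu\otimes\nu+G'A).$$
By (2.3),
$$0\le\varphi(G'')-\varphi(W'(G))+\varphi_1(G'')\,G'\operatorname{tr}A+CG'|A|^{1+\alpha}.$$
If $u(x)\notin J$, then (2.4) gives $\lambda\eta\le CG'|A|$. This proves (b), and shows that $G'>0$ in all cases. To obtain (a), use the first inequality in (2.4) and divide by $G'$. ∎

## 3. A phase contains the hull of its balls

Set $\beta=\alpha/3$ and $\sigma=\beta/2$. Then $\beta\le1/3$ and $(1-\beta)(1+\alpha)\ge1+\beta$.

**Proposition 5.** *There is $M_0$ with the following property. Let $M\ge M_0$, and let $\Sigma$ be a nonempty bounded set such that $B_M(z)\subset N$ for every $z\in\Sigma$. Let $L$ be the open $M/4$-neighborhood of $\Sigma$. Then there is a bounded set $V$ of finite perimeter with $L\subset V$ and $\overline V\subset N$ such that*
$$\operatorname{Per}(V\cap X)\le\operatorname{Per}(X)+C\int_{X\setminus V}\big(M+\operatorname{dist}(x,\Sigma)\big)^{-1-\sigma}dx \tag{3.1}$$
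*for every bounded set $X$ of finite perimeter. The same holds with $P$ in place of $N$.*

*Proof.* **Step 1: construction.** Let $\rho$ be a smooth function comparable to $M+\operatorname{dist}(\cdot,\Sigma)$, with $|\nabla\rho|\le C$ and $|D^2\rho|\le C/\rho$. For example, restrict to $\mathbb R^n\times\{0\}$ the Whitney regularized distance to $\overline\Sigma\times\{M\}$. Put
$$h=\rho^{-1-\sigma},\qquad a=\rho^{1-\beta}.$$

Let $V$ minimize $\operatorname{Per}(V)+\int_Vh$ among bounded sets containing $L$. A minimizer exists, because intersecting with a fixed ball containing $L$ does not increase the functional. After discarding a null set, every ball centered on $\overline V$ meets $V$ in positive measure. Comparing $V$ with $V\cup X$ and using (2.2) gives (3.1).

It remains to show that $\overline V\subset N$. The function
$$t\mapsto\min_{y\in\overline V}\big[\operatorname{dist}(y,N^c+te_n)-a(y)\big]$$
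is continuous, and positive for large $t$. It suffices to show that it has no zero $t\ge0$.

Suppose it has one. Replace $u$ by $u(\cdot-te_n)$, which preserves the hypothesis on $\Sigma$. Then
$$\operatorname{dist}(y,N^c)\ge a(y)\qquad\text{on }\overline V, \tag{3.2}$$
and $|x_1-y_1|=a(y_1)$ for some $y_1\in\overline V$ and $x_1\notin N$. Put $r=\rho(y_1)$. Since $r\ge cM_0$, we may take $r$ as large as needed.

**Step 2: doubling the variables.** Use the $(1,r^{-2})$-profile, and set
$$b(y)=a(y)-r^{-3/2}|y-y_1|^2,\qquad \Psi(x,y)=|x-y|-\tau(x)-b(y).$$
Let $(x,y)$ minimize $\Psi$ over $D\times\overline V$, and put $\ell=|x-y|$.

By (2.5), $\Psi(x,y)\le\Psi(x_1,y_1)\le C\log r$. By (2.5) and (3.2), $\ell-a(y)\ge-C\log r$. Therefore
$$|y-y_1|\le r^{4/5},\qquad|\ell-a(y)|\le C\log r.$$
It follows that $\rho(y)$ is comparable to $r$, that $\ell$ is comparable to $r^{1-\beta}$, and that
$$|\nabla b(y)|\le Cr^{-\beta},\qquad|D^2b(y)|\le Cr^{-1-\beta}. \tag{3.3}$$

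We claim that $y\notin\overline L$. Otherwise $r\le C\rho(y)\le CM$, and hence
$$\operatorname{dist}(x_1,\Sigma)\le M/4+r^{4/5}+r^{1-\beta}<M.$$
This contradicts $x_1\notin N$. So the obstacle $L$ imposes no constraint on $V$ near $y$.

**Step 3: the geometry at $y$.** Choose orthonormal coordinates $(\xi,s)\in\mathbb R^{n-1}\times\mathbb R$ with $y=0$ and $x=(0,\ell)$. Let $e$ be the unit vector in the $s$-direction.

The function $p(z)=|x-z|-b(z)$ attains its minimum over $\overline V$ at $0$, and $\nabla p(0)=-e-\nabla b(0)\ne0$. By (G2) and elliptic regularity, $\overline V$ is a smooth subgraph $\{s\le q(\xi)\}$ near $0$, with
$$q(0)=0,\qquad|\nabla q(0)|\le Cr^{-\beta},\qquad\operatorname{div}\frac{\nabla q}{\sqrt{1+|\nabla q|^2}}=h>0. \tag{3.4}$$

Set $k(\xi)=q(\xi)+b(\xi,q(\xi))$. The function
$$p(\xi,q(\xi))=\ell-k(\xi)+\frac{|\xi|^2}{2\ell}+o(|\xi|^2)$$
has a minimum at $0$. Thus $\nabla k(0)=0$ and $D^2k(0)\le I/\ell$. By (3.3),
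$$D^2k(0)=(1+\partial_sb(0))\,D^2q(0)+O(r^{-1-\beta}).$$
Hence $D^2q(0)\le Cr^{\beta-1}I$, and the equation in (3.4) improves this to $|D^2q(0)|\le Cr^{\beta-1}$. The same equation then gives
$$\Delta q(0)\ge h(y)-|\nabla q(0)|^2|D^2q(0)|\ge cr^{-1-\sigma}-Cr^{-1-\beta}.$$
Since $\sigma<\beta$, for large $r$ we obtain
$$|D^2k(0)|\le Cr^{\beta-1},\qquad\Delta k(0)\ge cr^{-1-\sigma}. \tag{3.5}$$

**Step 4: contradiction.** For $(\xi,s)\in D$ near $x$, the inequality $\Psi\big((\xi,s),(\xi,q(\xi))\big)\ge\Psi(x,y)$ reads
$$\tau(\xi,s)\le\tau(x)+(s-\ell)-\big(k(\xi)-k(0)\big).$$
Lemma 4(a), with $\nu=e$ and $A=-D^2k(0)\oplus0$, gives
$$\Delta k(0)\le C\big(r^{-2}+r^{-(1-\beta)(1+\alpha)}\big)\le Cr^{-1-\beta}.$$
This contradicts (3.5) when $M_0$ is large. ∎

The weight in (3.1) is integrable across a hypersurface. This will allow us to use the proposition with $M$ fixed while the diameter of $\Sigma$ tends to infinity.

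## 4. A flat boundary is almost covered by the opposite phase

We again use arbitrary orthonormal coordinates $(\xi,s)$, with $e$ the unit vector in the $s$-direction. Write $s^-=\max(-s,0)$.

**Proposition 6.** *Let $0<\delta\le1/20$ and $M>0$, and let $R$ be sufficiently large depending on $\delta$ and $M$. Suppose that*
$$|\operatorname{dist}(\cdot,N^c)-s^-|\le\delta^3R\qquad\text{in }B_{2R}. \tag{4.1}$$
*Then there is a compact set $\Sigma\subset\{|\xi|<(1-\delta)R,\ |s|<\delta R\}$ such that:*

1. *$B_M(z)\subset P$ for every $z\in\Sigma$;*
2. *$\Sigma$ lies in the graph of a $1$-Lipschitz function of $\xi$;*
3. *the projection of $\Sigma$ onto $\{s=0\}$ has measure at least $(1-C\delta)\,\omega R^{n-1}$.*

*Proof.* Use the $(\varepsilon,\eta)$-profile with $\eta=K/(\delta R)$. Below we choose $K$ depending only on $n,F,f$, and then $\varepsilon$ depending also on $\delta$. On the cylinder
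$$Y=\{(\xi,-t):|\xi|<(1-2\delta)R,\ \delta R<t<2\delta R\}$$
define
$$w(y)=\min_{x\in D}\big(|x-y|-\tau(x)\big).$$
For $y=(\xi,-t)\in Y$ and any minimizing point $x$, write
$$\ell=|x-y|,\qquad\nu=\frac{x-y}{\ell},\qquad z=y+w(y)\nu=x-\tau(x)\nu.$$
By (2.5) and (4.1), both $\ell$ and $w(y)$ are within $2\delta^3R$ of $t$. In particular they lie in $[\delta R/2,\,3\delta R]$.

**Step 1: location of the contact points.** We have $\tau\le|\cdot-y|-w(y)$ on $D$, with equality at $x$. So Lemma 4 applies with $A=(I-\nu\otimes\nu)/\ell$, for which $|A|\le2\eta/K$. If $K$ is large, part (b) forces $u(x)\in J$. Thus $0\le\tau(x)\le C_\varepsilon$.

Consequently $w=\operatorname{dist}(\cdot,\widetilde D)$ on $Y$, where
$$\widetilde D=\bigcup_{u(\tilde x)\in J}\{|\cdot-\tilde x|\le\tau(\tilde x)\},$$
and $z$ is a point of $\widetilde D$ nearest to $y$.

By (2.5) and (4.1), $z\cdot e\ge-2\delta^3R$. Also $z\cdot e\le w(y)-t\le2\delta^3R$. Hence $\nu\cdot e=(z\cdot e+t)/w(y)\ge1-4\delta^2$, and
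$$|z\cdot e|\le2\delta^3R,\qquad|\nu-e|\le3\delta,\qquad|\xi(z)|<(1-\delta)R. \tag{4.2}$$

Let $z_1,z_2$ be two such points, coming from $y_1,y_2$. The inequality $|z_2-y_1|\ge w(y_1)$ gives
$$(z_1-z_2)\cdot\nu_1\le\frac{|z_1-z_2|^2}{\delta R},$$
and the same holds with the indices exchanged. If $|z_1-z_2|\le\delta R/4$, these inequalities and (4.2) give
$$|(z_1-z_2)\cdot e|\le\tfrac12|z_1-z_2|.$$
If $|z_1-z_2|>\delta R/4$, this follows from the first bound in (4.2). So all the points $z$ lie on one $1$-Lipschitz graph.

**Step 2: the solution near a contact point.** For $v$ in a fixed bounded set and $R$ large,
$$u(z+v)\le G\big(|w(y)\nu+v|-w(y)\big),$$
with equality at the bounded vector $v=\tau(x)\nu$. As $R\to\infty$, the right-hand side differs from $g_J(\nu\cdot v)$ by $o(1)$, locally uniformly in $v$. By (P1) and the strong maximum principle, the same is true of $u(z+v)$, uniformly over all contact points.

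Choose $t_0>0$ with $g_J(t_0/2-M)>1-\gamma$. Then, for large $R$,
$$B_M(z+t_0e)\subset P\qquad\text{for all the points }z. \tag{4.3}$$

**Step 3: the Jacobian of $y\mapsto z$.** Since $w$ is a distance function, $\Phi(y)=(|y|^2-w(y)^2)/2$ is convex in $Y$. By Alexandrov's theorem, $w$ is twice differentiable at almost every $y\in Y$. Fix such a point and put $H=D^2w(y)$.

The function $|x-\cdot|-\tau(x)$ touches $w$ from above at $y$. Thus $\nabla w(y)=-\nu$ and $H\le(I-\nu\otimes\nu)/\ell$. Since $w$ is affine on the segment from $y$ towards $z$, we have $H\nu\cdot\nu=0$. Together these facts give $H\nu=0$. Write the eigenvalues of $H$ on $\nu^\perp$ as $(1-\mu_i)/\ell$, where $\mu_i\ge0$ and $1\le i\le n-1$.

Put $m_i=\min(1/\mu_i,n)$, with $1/0=\infty$. Let $B$ be the matrix with $B\nu=0$ and eigenvalue $m_i$ in the $i$-th eigendirection of $H$. By the definition of $w$, for small $v$ with $x+v\in D$,
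$$\begin{aligned}\tau(x+v)&\le|x+v-y-Bv|-w(y+Bv)\\&=\tau(x)+\nu\cdot v+\frac1{2\ell}\sum_{i=1}^{n-1}(1-2m_i+\mu_im_i^2)\,v_i^2+o(|v|^2).\end{aligned}$$
The $i$-th coefficient in the sum lies in $[1-2n,\,1-m_i]$. Lemma 4(a) therefore gives
$$\sum_i(1-m_i)\ge-C(K\varepsilon+\ell^{-\alpha})\ge-\delta,$$
provided we fix $\varepsilon$ small and then take $R$ large.

It follows that $\sum_i m_i\le n-1+\delta<n$, so $m_i=1/\mu_i$ for every $i$. The arithmetic–geometric mean inequality now gives $\prod_i\mu_i\ge e^{-\delta}$.

We have $\nabla\Phi(y)=z$ and $D^2\Phi(y)=I-\nu\otimes\nu-wH$. This matrix annihilates $\nu$. Since $w\le\ell$, its eigenvalues on $\nu^\perp$ satisfy
$$1-\frac w\ell+\frac w\ell\mu_i\ge\frac w\ell\mu_i.$$
Its cofactor matrix is the product of these eigenvalues times $\nu\otimes\nu$. Also $w/\ell\to1$ as $R\to\infty$. Hence
$$\det D^2_\xi\Phi(y)\ge(\nu\cdot e)^2(w/\ell)^{n-1}e^{-\delta}\ge1-2\delta. \tag{4.4}$$

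**Step 4: conclusion.** By Fubini's theorem, choose $t$ such that Step 3 applies at $(\xi,-t)$ for almost every $|\xi|<(1-2\delta)R$. Take a compact set $\mathcal K$ of such $\xi$ with measure at least $(1-C\delta)\omega R^{n-1}$.

The gradient of the convex function $\Phi(\cdot,-t)$ is injective on $\mathcal K$, because the Hessian is positive definite there. By the area formula and (4.4), the image of $\mathcal K$ has measure at least $(1-2\delta)|\mathcal K|$. The set
$$\Sigma=\{\nabla\Phi(\xi,-t)+t_0e:\xi\in\mathcal K\}$$
has all the required properties. ∎

## 5. Proof of Theorem 2

Given $x_k$ and $R_k\to\infty$, put $N_k=(N-x_k)/R_k$ and $P_k=(P-x_k)/R_k$. Along a subsequence, $\operatorname{dist}(\cdot,N_k^c)$ and $\operatorname{dist}(\cdot,P_k^c)$ converge locally uniformly to functions $d^-$ and $d^+$, which may be identically $+\infty$.

We call the disjoint open sets $E^\pm=\{d^\pm>0\}$ a *blow-down*. We have $d^\pm=\operatorname{dist}(\cdot,(E^\pm)^c)$. Compact subsets of $E^-$ and $E^+$ lie in $N_k$ and $P_k$, respectively, for large $k$.

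**Proposition 7.** *In every blow-down, $E^-$ and $E^+$ are perimeter minimizers in $\mathbb R^n$, represented as in Section 2.2.*

*Proof.* By symmetry it suffices to treat $E=E^-$. We may assume $E\ne\emptyset,\mathbb R^n$.

**Step 1: outward minimality.** Let $\mathcal K\subset E$ be compact and nonempty. For large $k$, apply Proposition 5 to $x_k+R_k\mathcal K$ with $M=c_{\mathcal K}R_k$. After rescaling, the weight in (3.1) is at most $C_{\mathcal K}R_k^{-\sigma}$.

Let $\mathcal K$ exhaust $E$ slowly as $k\to\infty$. We obtain sets $V_k$ with $\overline{V_k}\subset N_k$, which eventually contain each compact subset of $E$, and numbers $\varepsilon_k\to0$ such that
$$\operatorname{Per}(V_k\cap X)\le\operatorname{Per}(X)+\varepsilon_k|X\setminus V_k|\qquad\text{for all bounded }X. \tag{5.1}$$
Taking $X$ to be a ball gives local perimeter bounds. So a subsequence converges in $L^1_{\rm loc}$ to a set $V_\infty\supset E$.

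Fix $z$ and let $m(r)=|B_r(z)\setminus V_k|$. The isoperimetric inequality and (5.1) with $X=B_r(z)$ give
$$c\,m^{(n-1)/n}\le\operatorname{Per}(B_r(z)\setminus V_k)\le2m'+\varepsilon_km\qquad\text{for a.e. }r.$$
For $r\le1$ and large $k$, the last term can be absorbed. Integrating, we find $c_0>0$ such that $m(r)<c_0r^n$ implies $m(r/2)=0$. In that case $B_{r/2}(z)\subset\overline{V_k}\subset N_k$.

Thus $z\in E$ whenever $|B_r(z)\setminus V_\infty|<c_0r^n$ for some $r\le1$. It follows that $V_\infty=E$ almost everywhere, and that
$$|B_r(z)\setminus E|\ge c_0r^n\qquad\text{for }z\notin E,\ r\le1. \tag{5.2}$$
In particular, $E$ is the representative described in Section 2.2.

By lower semicontinuity in (5.1), $\operatorname{Per}(E\cap X)\le\operatorname{Per}(X)$ for all bounded $X$. Taking $X=E'\cap B$ gives
$$\operatorname{Per}(E;B)\le\operatorname{Per}(E';B)\qquad\text{if }E'\supset E\text{ and }E'\setminus E\Subset B. \tag{5.3}$$

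**Step 2: reduction of inward minimality.** Let $T\subset E$ be bounded and of finite perimeter, and put $\Gamma=\partial^*T\cap\partial^*E$. If $T\Subset B$, then
$$\operatorname{Per}(E\setminus T;B)=\operatorname{Per}(E;B)+\operatorname{Per}(T)-2\mathcal H^{n-1}(\Gamma).$$
We will prove
$$2\mathcal H^{n-1}(\Gamma)\le\operatorname{Per}(T). \tag{5.4}$$
This shows that removing a bounded set from $E$ does not decrease its perimeter. Together with (5.3), it follows that for any competitor $E'$, both $E\cap E'$ and $E\cup E'$ have at least the perimeter of $E$. By (2.2), so does $E'$.

**Step 3: a covering of $\Gamma$.** Fix a small $\delta>0$. At $z\in\Gamma$, the sets $T$ and $E$ blow up in $L^1_{\rm loc}$ to the same half-space. Write it as $\{s<0\}$ in coordinates $(\xi,s)$ centered at $z$, and let
$$Q=\{|\xi|<(1-\delta)r,\ |s|<\delta r\}.$$
For all sufficiently small $r$:

- (i) $|d^--s^-|\le\delta^3r/2$ in $B_{2r}(z)$;
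- (ii) $|T\cap B_r(z)\cap\{s>0\}|\le\delta^2r^n$;
- (iii) $\operatorname{Per}(Q)-\operatorname{Per}(T\cap Q)\le C\delta r^{n-1}$;
- (iv) $\mathcal H^{n-1}(\Gamma\cap\overline{B_r(z)})\le(1+\delta)\omega r^{n-1}$.

Property (i) follows from the $L^1$ convergence and (5.2). Property (iii) follows from lower semicontinuity of perimeter under the blow-up. Properties (ii) and (iv) hold at every point of $\partial^*T$.

By the Vitali–Besicovitch theorem, finitely many disjoint closed balls of this kind cover a fraction $1-\delta$ of the measure of $\Gamma$. Denote the open balls by $B_i$, their radii by $r_i$ and their cylinders by $Q_i$. Put
$$\mathcal A=\omega\sum_ir_i^{n-1},\qquad X=T\cup\bigcup_iQ_i.$$
By (iv), (iii) and (2.2),
$$\mathcal A\ge(1-2\delta)\mathcal H^{n-1}(\Gamma),\qquad\operatorname{Per}(X)\le\operatorname{Per}(T)+C\delta\mathcal A. \tag{5.5}$$

**Step 4: the hull in the opposite phase.** Fix $M\ge M_0$. By (i), for large $k$ we can apply Proposition 6 in the original variables to each ball $x_k+R_kB_i$. Let $\Sigma_k$ be the union of the resulting sets. Apply Proposition 5 to $\Sigma_k$ **in the phase $P$**, and let $U_k\subset P_k$ be the rescaled hull.

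The set $\Sigma_k$ lies in a fixed number of $1$-Lipschitz graphs. Integrating across each graph gives
$$\int_{x_k+R_kX}\big(M+\operatorname{dist}(x,\Sigma_k)\big)^{-1-\sigma}dx\le C_*R_k^{n-1}M^{-\sigma}.$$
Here $C_*$ depends on $X$ and on the number of balls, but not on $k$ or $M$. Therefore
$$\operatorname{Per}(U_k\cap X)\le\operatorname{Per}(X)+CC_*M^{-\sigma}. \tag{5.6}$$

We bound the left-hand side from below by slicing. In the coordinates of $B_i$, consider the segments $\{\xi\}\times(-2\delta r_i,2\delta r_i)$ with $|\xi|<(1-\delta)r_i$. They lie in $B_i$, and each has three parts.

- The bottom part $\{s<-\delta r_i\}$ lies in $N_k$ by (i), so it misses $U_k$.
- The middle part meets $U_k\cap Q_i$ in positive length, for a set of $\xi$ of measure at least $(1-C\delta)\omega r_i^{n-1}$. This is because the hull contains a neighborhood of $\Sigma_k$.
- On the top part $\{s>\delta r_i\}$, the set $X$ coincides with $T$. By (ii), this part has positive length outside $X$, except for a set of $\xi$ of measure at most $\delta r_i^{n-1}$.

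So the characteristic function of $U_k\cap X$ has variation at least $2$ on the segment, for a set of $\xi$ of measure at least $(1-C\delta)\omega r_i^{n-1}$. Summing over $i$,
$$\operatorname{Per}(U_k\cap X)\ge(2-C\delta)\mathcal A.$$
Combine this with (5.5) and (5.6), and let $M\to\infty$. We get
$$(2-C\delta)(1-2\delta)\mathcal H^{n-1}(\Gamma)\le\operatorname{Per}(T).$$
Letting $\delta\to0$ proves (5.4). ∎

We next show that no room is left between the two phases.

**Proposition 8.** *In every blow-down, $\partial E^-=\partial E^+$, and $E^-\cup E^+$ is dense.*

*Proof.* **Step 1: balls grow.** There are $r_0$ and $C_0$ such that, if $r\ge r_0$ and $B_r(x)\subset N$, then $N\cap B_{C_0r}(x)$ contains a ball of radius $2r$.

Indeed, by (G1) we can choose $C_0$ so that every minimizer containing $B_1$ contains a ball of radius $3$ inside $B_{C_0}$. If the claim failed along a sequence $r\to\infty$, the corresponding blow-down would contradict Proposition 7. The same argument applies to $P$.

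By iteration, $B_{r_0}(x)\subset N$ implies that $N\cap B_R(x)$ contains a ball of radius $cR$ for every $R\ge Cr_0$. Hence, in any blow-down,
$$B_{r_0}(y_k)\subset N\ \text{ and }\ \frac{y_k-x_k}{R_k}\to z\quad\Longrightarrow\quad z\in\overline{E^-}. \tag{5.7}$$
The same holds for $P$ and $E^+$.

**Step 2: the boundaries agree.** Let $z\in\partial^*E^-$. Property (i) above holds at $z$ for all small $r$. Proposition 6 with $M=r_0$ and (5.7) show that $\overline{E^+}$ meets $\overline{B_r(z)}$ for all small $r$. Since $E^+$ is open and disjoint from $E^-$, we get $z\in\partial E^+$. Taking closures and using symmetry gives $\partial E^-=\partial E^+$.

At $\mathcal H^{n-1}$-almost every point of this common boundary, both sets have density $1/2$. So $E^-\cup E^+$ has zero perimeter. Being open, it is either empty or dense.

**Step 3: the union is not empty.** Let $\Omega$ be the set of centers of balls of radius $r_0$ contained in $N$ or in $P$. It is nonempty by (1.2).

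Suppose that $R_k=\operatorname{dist}(x_k,\Omega)\to\infty$ for some points $x_k$. In the corresponding blow-down, $E^-\cup E^+$ misses $B_1$. It is also nonempty, by (5.7). This contradicts Step 2.

Thus $\operatorname{dist}(\cdot,\Omega)$ is bounded. By (5.7), the union $E^-\cup E^+$ is nonempty in every blow-down, and hence dense. ∎

Propositions 7 and 8 give the partition and part 1 of Theorem 2. Part 2 follows from (2.1). By part 2, limit points of $\{u_k=c\}$ lie in $S$. Conversely, every ball centered on $S$ meets both $E^-$ and $E^+$, so it meets $\{u_k=c\}$ for large $k$. This proves Theorem 2. ∎

**Corollary 9.** *There are $r_1>0$ and $p\in(0,1]$ such that:*

*(a) for $x\in Z$ and $r\ge r_1$, both $N\cap B_r(x)$ and $P\cap B_r(x)$ contain a ball of radius $cr$;*

*(b) for all $x$ and all $r_1\le M\le R$,*
$$|\{\operatorname{dist}(\cdot,Z)<M\}\cap B_{3R}(x)|\le C(M/R)^pR^n.$$

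*Proof.* A blow-down centered at points of $Z$ has $0\in S$. So (a) follows from (G1) by contradiction.

By (a), there is a fixed integer $K$ with the following property. If a cube of side at least $CM$ is divided into $K^n$ equal subcubes, then one of them misses the $M$-neighborhood of $Z$. Each successive subdivision therefore reduces the remaining volume by the factor $1-K^{-n}$. This gives (b). ∎

## 6. Improvement of flatness

For $x\in Z$ and $R>0$, let $\operatorname{fl}(x,R)$ be the least $\delta\ge0$ for which some unit vector $\nu$ satisfies
$$B_R(x)\cap\{(y-x)\cdot\nu<-\delta R\}\subset N,\qquad B_R(x)\cap\{(y-x)\cdot\nu>\delta R\}\subset P.$$

**Proposition 10.** *There are $\theta\in(0,1)$ and $\delta_0,\sigma_1,R_0>0$ such that, if $x\in Z$, $R\ge R_0$ and $\operatorname{fl}(x,R)\le\delta_0$, then*
$$\operatorname{fl}(x,\theta R)\le\tfrac12\operatorname{fl}(x,R)+CR^{-\sigma_1}.$$

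*Proof.* **Step 1: two almost complementary hulls.** Let $M=R^{1-\sigma/4}$ and $\varepsilon=R^{-p\sigma/4}$. Apply Proposition 5 to the sets
$$\{y\in B_{3R}(x):B_M(y)\subset N\}\qquad\text{and}\qquad\{y\in B_{3R}(x):B_M(y)\subset P\}.$$
Both are nonempty by Corollary 9(a). Rescale $B_R(x)$ to $B_1$, keeping the names $N,P,Z$. Call the rescaled hulls $V\subset N$ and $U\subset P$.

Since $RM^{-1-\sigma}\le R^{-\sigma/2}\le\varepsilon$, we have
$$\operatorname{Per}(V\cap X),\ \operatorname{Per}(U\cap X)\le\operatorname{Per}(X)+C\varepsilon\qquad\text{for }X\subset B_3. \tag{6.1}$$
A ball that misses $Z$ lies in a single phase. So Corollary 9(b) gives $|B_3\setminus(V\cup U)|\le C\varepsilon$. Choose a generic radius $t\in(2,3)$ such that $B=B_t$ satisfies
$$\mathcal H^{n-1}(\partial B\setminus(V\cup U))\le C\varepsilon. \tag{6.2}$$

Let $E$ be any set of finite perimeter with $E\triangle V\subset B_1$. We apply (6.1) three times: to $V$ with $X=B\setminus U$, to $U$ with $X=B\setminus(V\cap E)$, and to $V$ with $X=B\cap E$. By (6.2), the terms on $\partial B$ cancel up to $C\varepsilon$. The three inequalities are
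$$\begin{aligned}\operatorname{Per}(V;B)&\le\operatorname{Per}(U;B)+C\varepsilon,\\ \operatorname{Per}(U;B)&\le\operatorname{Per}(V\cap E;B)+C\varepsilon,\\ \operatorname{Per}(V\cap E;B)&\le\operatorname{Per}(E;B)+C\varepsilon.\end{aligned}$$
Adding them,
$$\operatorname{Per}(V;B)\le\operatorname{Per}(E;B)+C\varepsilon. \tag{6.3}$$

**Step 2: approximation by a regular set.** Now let $E$ minimize $\operatorname{Per}(E;B)+\sqrt\varepsilon\,|E\triangle V|$ among sets with $E\triangle V\subset B_1$. Then $E$ is a $\sqrt\varepsilon$-minimizer in $B_1$. Comparison with $V$ and (6.3) give $|E\triangle V|\le C\sqrt\varepsilon$. Therefore
$$|E\cap P\cap B_1|+|(N\setminus E)\cap B_1|\le C\sqrt\varepsilon. \tag{6.4}$$

Put $\varepsilon_1=C_1\varepsilon^{1/(2n)}$ with $C_1$ large. For large $R$ and $y\in B_{3/4}$, we claim:

- (a) If $B_{\varepsilon_1}(y)\subset E$, then $y\in N$. If $B_{\varepsilon_1}(y)\cap E=\emptyset$, then $y\in P$.
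- (b) If $B_{\varepsilon_1}(y)\subset N$, then $y\in E$. If $B_{\varepsilon_1}(y)\subset P$, then $y\notin E$.

To prove (a), suppose $y\notin N$. Then $B_{\varepsilon_1/2}(y)$ either lies in $P$ or meets $Z$. By Corollary 9(a), in both cases $|P\cap B_{\varepsilon_1}(y)|\ge c\varepsilon_1^n$. If $B_{\varepsilon_1}(y)\subset E$, this contradicts (6.4). The second statement is symmetric. The proof of (b) is the same, with the density estimates (G1) in place of Corollary 9(a).

**Step 3: conclusion.** Let $\delta=\operatorname{fl}(x,R)$. By (b), in $B_{3/4}$ the set $E$ lies between the half-spaces $\{y\cdot\nu<\pm(\delta+2\varepsilon_1)\}$. Since $0\in Z$, (a) gives a point $y_0\in\partial E$ with $|y_0|\le\varepsilon_1$.

Apply (G3) at $y_0$ with $r=3\theta$ and $\kappa=\sqrt\varepsilon$, noting that $\sqrt\kappa\le\varepsilon_1$. Take $R_0$ so large that $\varepsilon_1\le\theta$. Using (a) again, we obtain
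$$\theta\operatorname{fl}(x,\theta R)\le C(\delta+\varepsilon_1)\theta^{5/4}+2\varepsilon_1.$$
Choose $\theta$ so that $C\theta^{1/4}\le1/2$. The proposition follows with $\sigma_1=p\sigma/(8n)$. ∎

## 7. Proofs of Theorems 3 and 1

### Proof of Theorem 3

Suppose that a blow-down with $x_k=0$ has $E^\pm=\{\pm y\cdot\nu>0\}$. The hyperplane passes through the origin because any fixed point of $Z$ rescales to $0$. For every $x\in Z$ we then have $\operatorname{fl}(x,R_k)\to0$.

**Step 1: uniform flatness.** Fix a large $R_1\ge R_0$, independent of $x$. For large $k$, Proposition 10 and induction on $j$ give
$$\operatorname{fl}(x,\theta^jR_k)\le\operatorname{fl}(x,R_k)+2C(\theta^jR_k)^{-\sigma_1}\le\delta_0\qquad\text{as long as }\theta^jR_k\ge R_1.$$
Also $\operatorname{fl}(x,r)\le(R/r)\operatorname{fl}(x,R)$ for $r\le R$. Letting $k\to\infty$, we get $\operatorname{fl}(x,R)\le CR^{-\sigma_1}$ for all $R\ge R_1$.

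The optimal normals at scales $R$ and $R'\in[R,2R]$ then differ by at most $CR^{-\sigma_1}$. They therefore converge at this rate as $R\to\infty$, and their limit must be $\nu$. So for all $x\in Z$, $R\ge R_1$ and $y\in B_R(x)$,
$$(y-x)\cdot\nu>CR^{1-\sigma_1}\Rightarrow y\in P,\qquad(y-x)\cdot\nu<-CR^{1-\sigma_1}\Rightarrow y\in N. \tag{7.1}$$

Fix a unit vector $e$ with $e\cdot\nu>0$. By (7.1), there is $t_0$ such that $x+te\in P$ for all $x\in Z$ and $t\ge t_0$. Also by (7.1), every ray $\{x-se:s\ge0\}$ eventually enters $N$. If $x\notin N$, this ray therefore meets $Z$. It follows that
$$x\notin N,\ t\ge t_0\quad\Longrightarrow\quad x+te\in P. \tag{7.2}$$

**Step 2: sliding.** The function $m(t)=\sup_x[u(x)-u(x+te)]$ is continuous. We claim that if $m(t)>0$, then some $x$ satisfies
$$u(x)>u(x+te),\qquad u(x)>-1+2\gamma,\qquad u(x+te)<1-2\gamma. \tag{7.3}$$

To see this, take a maximizing sequence $x_j$ and a limit $U$ of $u(x_j+\cdot)$. Then $U(0)>U(te)$, and (P2) gives $f(U(0))\le f(U(te))$. Since $f$ is strictly increasing on $[-1,-1+2\gamma]$ and on $[1-2\gamma,1]$, this forces $U(0)>-1+2\gamma$ and $U(te)<1-2\gamma$. So $x_j$ satisfies (7.3) for large $j$.

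By (7.2) and (7.3), $m(t)\le0$ for $t\ge t_0$. Suppose that $m(t)>0$ for some $t>0$, and let $t_*\in(0,t_0]$ be the supremum of such $t$. By continuity, $m(t_*)\le0$.

Take $t_j\to t_*$ with $m(t_j)>0$, and points $x_j$ satisfying (7.3) for $t_j$. A limit $U$ of $u(x_j+\cdot)$ satisfies $U\le U(\cdot+t_*e)$, with equality at $0$. By (P2), $U$ is periodic with period $t_*e$. But $U(t_*e)\le1-2\gamma$, whereas (7.2) gives $U(te)\ge1-\gamma$ for all $t\ge t_0$. This is a contradiction.

Thus $u$ is nondecreasing in every direction $e$ with $e\cdot\nu>0$. By continuity it is constant along $\nu^\perp$. Its profile is a monotone solution of $U''=W'(U)$ with limits $\pm1$, and hence a translate of $g$.

**Step 3: linear growth.** Suppose $\{u=0\}\subset\{|x_n|\le K(1+|x'|)\}$, and take a blow-down with $x_k=0$. By (1.2), $E^--te_n\subset E^-$ for $t\ge0$. By Theorem 2, $E^-$ is then the perimeter-minimizing subgraph of a function bounded in absolute value by $K|x'|$. Such a function is a smooth entire solution of the minimal surface equation with linear growth, and is therefore affine [Gi, Chapters 14 and 17]. So $S$ is a hyperplane. ∎

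### Proof of Theorem 1

Take any blow-down with $x_k=0$. By Theorem 2, $E^-$ is a perimeter minimizer with $0\in\partial E^-$. By (1.2), $E^--te_n\subset E^-$ for all $t\ge0$.

For $n\le8$, such a set is a half-space, by the classical solution of the Bernstein problem [Gi]. We recall the argument. For $n\le7$ every nontrivial minimizer is a half-space, by Simons' theorem.

For $n=8$, a tangent cone at infinity is smooth away from the origin. Its link is a closed minimal hypersurface of the sphere, and is connected by Frankel's theorem. On the link, the component $\nu_n\ge0$ of the outer normal satisfies
$$\Delta\nu_n+|\mathrm{II}|^2\nu_n=0.$$
Hence $\nu_n$ is constant and $|\mathrm{II}|^2\nu_n=0$. If $\nu_n>0$, the cone is flat. If $\nu_n=0$, the cone is invariant under translation along $e_n$, so it is smooth at the origin and again flat. The monotonicity formula now shows that $E^-$ is a half-space.

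Theorem 3 completes the proof. ∎
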